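\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\EE}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ind}[1]{\mathbf{1}_{[#1]}}
\newcommand{\Po}{\mathrm{Po}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\hjnp}{\cH^j(n,p)}
\newcommand{\Gout}{G^{\mathrm{out}}}
\newcommand{\Gin}{G^{\mathrm{in}}}
\newcommand{\pout}{p_{\mathrm{out}}}

\begin{document}
\title[Clique decompositions of random hypergraphs]{The threshold exponent for clique decompositions of random hypergraphs}
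\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider decompositions of the random $j$-uniform hypergraph with edge probability $p$ into cliques on $k$ vertices, for arbitrary $k>j\ge2$. We show that once $p$ exceeds by a polylogarithmic factor the density at which a typical edge lies in a clique, divisibility is the only obstruction. With high probability all but $O(n^{j-1})$ edges can then be split into cliques, and random regular graphs of the corresponding degree can be split exactly. For triangles this proves a conjecture of Yuster up to the polylogarithmic factor, lowering the required density from $n^{-1/3+o(1)}$ to $n^{-1/2}(\log n)^{O(1)}$.
\end{abstract}

\maketitle
\noindent Keywords: \emph{random hypergraphs, clique decompositions, threshold, absorption}\\
Mathematics Subject Classification: 05C65, 05C70, 05C80, 05B05

\section{Introduction}

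\subsection{Preliminaries and main results}
A recurring principle in the theory of random graphs is that a global property is delayed only by its smallest obstruction. Bollob\'as and Thomason~\cite{BT} showed that for connectivity this is an isolated vertex. Cooley, Kang and Koch~\cite{CKK} showed that for $j$-connectivity of random $k$-uniform hypergraphs it is an isolated $j$-set, i.e.\ one which lies in no edge. Isolated $j$-sets also obstruct a far more rigid property, in which the $k$-sets must partition the $j$-sets instead of merely linking them.

In this paper we study that property for the cliques of a random hypergraph. Let $k>j\ge2$ and $r=\binom kj$. A \emph{$j$-graph} is a set of $j$-subsets of $[n]$. A \emph{block} is a $k$-set $K$ of vertices, and $\partial K$ denotes the set of its $j$-subsets. A \emph{packing} of a $j$-graph $G$ is a family of blocks whose \emph{cliques} $\partial K$ are disjoint and contained in $G$. The uncovered part of $G$ is the \emph{leave}, and $G$ is \emph{decomposable} if some packing has empty leave. There are two evident necessary conditions:
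\begin{itemize}
\item no edge of $G$ is isolated, in the sense of lying in no clique of $G$;
\item $G$ is \emph{divisible}, i.e.\ for $0\le i<j$ the degree of every $i$-set is a multiple of $\binom{k-i}{j-i}$.
\end{itemize}

We write $\hjnp$ for the random $j$-graph containing each $j$-set independently with probability $p$, and \emph{whp} for ``with probability tending to $1$ as $n\to\infty$''. The expected number of cliques on an edge of $\hjnp$ has order $(p/p_0)^{r-1}$, where
\[
p_0=n^{-(k-j)/(r-1)}.
\]
So almost all edges are isolated when $p=o(p_0)$. For graphs, $p_0=n^{-2/(k+1)}$. Our main result is that slightly above $p_0$ only divisibility matters. Since $\hjnp$ is rarely divisible, we allow it to be corrected by an arbitrary $j$-graph of small degree.

\begin{theorem}\label{thm:main}
For all $k>j\ge2$ there is a constant $C$ such that if $p\ge(\log n)^Cp_0$, then whp $G=\hjnp$ has the following property. Let $U$ be any $j$-graph disjoint from $G$ in which every $(j-1)$-set has degree at most $pn/(\log n)^{70}$. If $G\cup U$ is divisible, then it is decomposable.
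\end{theorem}

Yuster~\cite{Yuster} conjectured that a random graph has a triangle packing with at most $3n$ uncovered edges already when $p$ has order $\sqrt{\log n/n}$. Delcourt, Kelly and Postle~\cite{DKP} obtained a linear leave for $p\ge n^{-1/3+o(1)}$, and for larger cliques when $p\ge n^{-1/(k+1/2)+o(1)}$. They also proved the analogous results for random regular graphs. For $j\ge3$, Keevash's existence theorem~\cite{K14} applies when $p\ge n^{-\eps}$ for some small $\eps=\eps(k,j)$. The threshold for the fractional relaxation was recently determined by Tran~\cite{Tran}. To our knowledge, the correct exponent for the integral problem was not known for any pair $k>j\ge2$.

The proof of Theorem~\ref{thm:main} rests on a result which may be of independent use. We add $j$-graphs as vectors, and call a multigraph decomposable if it is a sum of cliques $\partial K$. A \emph{cap} on a $j$-set $f$ is a set $\partial K\setminus\{f\}$ with $K\supseteq f$. A \emph{crown} on a block $Q$ consists of one cap on each $j$-set of $Q$, and we identify it with the sum of these caps. We say that $R$ \emph{absorbs} a family $\cT$ of crowns if $R+\sum_{F\in\cB}F$ is decomposable for every subfamily $\cB\subseteq\cT$. Finally, a multigraph or non-negative weight function on $j$-sets is \emph{$\theta$-bounded} if the $j$-sets containing any given $(j-1)$-set have total weight at most $\theta n$.

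\begin{theorem}\label{thm:most}
For all $k>j\ge2$ there is a constant $C$ such that the following holds for $p\ge(\log n)^Cp_0$. Let $W$ be an $O(1/\log n)$-bounded $j$-graph. Let $\cT$ be a family of crowns whose sum is $p(\log n)^{-25}$-bounded and has multiplicities at most $(\log n)^2$. Then whp some $R\subseteq\hjnp\setminus W$ absorbs a subfamily of $\cT$ which omits at most $pn^j(\log n)^{-100}$ crowns.
\end{theorem}

Theorem~\ref{thm:main} has the following two consequences.

\begin{cor}\label{cor:packing}
For all $k>j\ge2$ there is a constant $C$ such that the following hold.
\begin{enumerate}
\item If $n^{-j}\ll p\ll p_0$, then whp every packing of $\hjnp$ covers only an $o(1)$ proportion of its edges.
\item If $p\ge(\log n)^Cp_0$, then whp $\hjnp$ has a packing whose leave has $O(n^{j-1})$ edges. For $(k,j)=(3,2)$ the leave has at most $n+4$ edges.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:regular}
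For every $k\ge3$ there is a constant $C$ such that the following holds. If $k-1$ divides $d$, $k(k-1)$ divides $nd$ and
\[
(\log n)^Cn^{1-2/(k+1)}\le d\le n/(\log n)^C,
\]
then whp the random $d$-regular graph on $n$ vertices decomposes into copies of $K_k$.
\end{cor}

Larger degrees are covered by~\cite{DKP}. We stress that these results fix the exponent of $n$ but not the power of the logarithm.

\subsection{Methods}
We follow the refined absorption framework of Delcourt and Postle~\cite{DP}, whose anti-edges are our caps. It reduces Theorem~\ref{thm:main} to absorbing a given family of crowns. In~\cite{DKP} the absorber is assembled from configurations of bounded size, which must be present in the random graph, and this costs a power of $n$.

The main new idea is to find one large absorber by counting. Whichever subfamily of crowns is added to a random $j$-graph, the result can be almost decomposed. There are far fewer possible leaves than subfamilies, so a dense set of subfamilies shares a leave, and this set shatters a large subfamily. We can control the shattered crowns but not the others. However, a crown on a block $K$ needs no control if $\partial K$ happens to be present, and we arrange this using the spread theorem of Frankston, Kahn, Narayanan and Park~\cite{FKNP}. This gives Theorem~\ref{thm:most}. To pass from most crowns to all of them, we replace each crown by random ones and hide these in a symmetric Poisson process.

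Our gadget comes from Keevash's splitting and elimination of cliques~\cite{K24}. The idea of attaching random gadgets to a refined absorber and then applying~\cite{FKNP} is from~\cite{DKP2}.

\subsection{Notation and definitions}
We fix $k>j\ge2$, on which all implicit constants may depend, and ignore rounding. We write $L=\log n$ and $D=D(p)=p^{r-1}n^{k-j}$. We call $p$ \emph{admissible} if $D(p)\ge L^C$, where $C$ is large enough for the statement at hand. Each statement uses only those proved before it, at densities at least $pL^{-100}$, so these constants can be chosen in order. \emph{Sparse} means $O(1/L)$-bounded, and \emph{wvhp} means with probability $1-n^{-\omega(1)}$.

If $w$ is $\theta$-bounded, then the $j$-sets containing a set $I$ with $|I|<j$ have total weight at most $\theta n^{j-|I|}$. Hence for every set $T$ of at most $k$ vertices,
\begin{equation}\label{eq:bounded}
\sum_{K\supseteq T}\ \sum_{f\in\partial K,\,f\not\subseteq T}w(f)=O\big(\theta n^{k-|T|}\big).
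\end{equation}
By convexity, $(\binom sj-1)/(s-j)$ is non-decreasing in $s$. So for $j<s\le k$ and admissible $p$,
\begin{equation}\label{eq:balanced}
p^{\binom sj-1}n^{s-j}\ge D^{1/k},\qquad\text{equivalently}\qquad n^{k-s}p^{r-\binom sj}\le D^{1-1/k}.
\end{equation}
In particular $pn\ge p^jn\ge D^{1/k}$, and wvhp $\hjnp$ is $2p$-bounded.

\section{Cliques in $\hjnp$}\label{sec:cliques}

We begin with a counting lemma. Let $\beta=1/(3k)$.

\begin{lemma}\label{lem:count}
Let $p$ be admissible and let $G$ contain each $j$-set independently with probability at most $p$. Let $w$ be $p$-bounded with values at most $L^{10}$, and let $T$ be a set with $j\le|T|\le k$. Put $E_K=\{f\in\partial K:f\not\subseteq T\}$ and
\[
Y=\sum_{K\supseteq T}\Big(c_K\Ind{E_K\subseteq G}+\sum_{f\in\partial K,\,f\ne T}c_{K,f}\Ind{E_K\setminus\{f\}\subseteq G}\Big),
\]
where $0\le c_K\le1$ and $0\le c_{K,f}\le w(f)$. If $|T|=j$, then $\EE Y=O(D)$ and wvhp $|Y-\EE Y|\le D^{1-\beta}$. If $|T|>j$, then wvhp $Y\le D^{1-\beta}$.
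\end{lemma}

\begin{proof}
Let $E'$ be the largest expectation of a partial derivative of positive order of the polynomial $Y$, and let $E=\max\{\EE Y,E'\}$. The Kim--Vu inequality~\cite{KV} states that wvhp $|Y-\EE Y|=O(\sqrt{EE'}L^{2r})$.

Consider the derivative with respect to some $j$-sets which together with $T$ span a set $T'$ of size $s>j$. The terms with no $f$ or with $f\subseteq T'$ contribute $O(L^{10}n^{k-s}p^{r-\binom sj})$ to its expectation. By~\eqref{eq:bounded}, the others contribute $O(pn^{k-s}p^{r-\binom sj-1})$. So $E'=O(L^{10}D^{1-1/k})$ by~\eqref{eq:balanced}. The same calculation with $T'=T$ gives this bound for $\EE Y$ when $|T|>j$, and gives $\EE Y=O(D)$ when $|T|=j$.
\end{proof}

Suppose that every $j$-set has a cap in $G$. By a \emph{random cap} on $f$ we mean a uniformly random one contained in $G$. The \emph{$w$-load} of a $j$-set $g$ in $G$ is $\sum_fw(f)\Pr(g\in\text{random cap on }f)$.

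\begin{lemma}\label{lem:load}
Let $p$ be admissible, let $W$ be sparse and let $G=\hjnp\setminus W$. Let $w$ be $\theta p$-bounded with $\theta\le1$ and values at most $L^{10}$. Then wvhp every $j$-set has $\Theta(D)$ caps in $G$, a random cap on any $j$-set contains any given $j$-set with probability $O(D^{-\beta})$, and all $w$-loads are $O(\theta+D^{-\beta})$.
\end{lemma}

\begin{proof}
By~\eqref{eq:bounded}, almost all caps on $f$ avoid $W$. Apply Lemma~\ref{lem:count} with $T=f$, with $T=f\cup g$, and with $T=g$ and $c_{K,f}=w(f)$. In the last case $\EE Y=O(\theta D)$ by~\eqref{eq:bounded}.
\end{proof}

The next lemma provides disjoint caps for all bounded $j$-graphs simultaneously.

\begin{lemma}\label{lem:caps}
Let $p$ be admissible, let $W$ be sparse and let $G=\hjnp\setminus W$. Then wvhp, for every $pL^{-10}$-bounded $j$-graph $U$ we can choose $L^7$ caps in $G$ on each $f\in U$ so that all chosen caps are disjoint.
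\end{lemma}

\begin{proof}
Haxell's theorem~\cite{Haxell} states that families of $(r-1)$-sets have pairwise disjoint representatives provided that, for every $a\ge1$, the members of any $a$ of the families cannot all be met by $(2r-3)(a-1)$ elements. So it suffices to prove the following. Whenever $U$ is $pL^{-10}$-bounded with $u=|U|\ge1$, and $Z$ is a set of at most $2rL^7u$ $j$-sets, some $f\in U$ has a cap in $G\setminus Z$. There are $\exp(O(uL^8))$ such pairs $(U,Z)$ for each $u$.

Fix one of them. By~\eqref{eq:bounded}, each $j$-set lies in $O(L^{-10}n^{k-j})$ caps on members of $U$. Hence almost all of the $u\binom{n-j}{k-j}$ caps avoid $W\cup Z$, and the expected number of these in $G$ is $\mu=\Theta(uD)$.

Condition on one such cap being present, with block $K$. Consider the caps $\partial K'\setminus\{f'\}$ which meet it, itself included, and let $s=|K\cap K'|\ge j$. The expected number present with $f'\not\subseteq K$ is $O(pL^{-10}n^{k-s}p^{r-1-\binom sj})=O(L^{-10}D)$. If $f'\subseteq K$, then $s>j$, and the expected number is $O(n^{k-s}p^{r-\binom sj})=O(D^{1-1/k})$. Janson's inequality~\cite[Theorem~2.18]{JLR} now bounds the probability that no cap is present by $\exp(-\Omega(\mu L^{10}/D))=\exp(-\Omega(uL^{10}))$. A union bound completes the proof.
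\end{proof}

For approximate decompositions we quote the following result.

\begin{theorem}[Ehard, Glock and Joos~\cite{EGJ}]\label{thm:EGJ}
Let $\delta\in(0,1)$, $\eps=\delta/(50r^2)$, and let $\Delta$ be sufficiently large. Let $H$ be an $r$-uniform hypergraph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\eps^2})$ edges. Consider at most $\exp(\Delta^{\eps^2})$ non-negative weight functions $w$ on its edges, each with $w(H)\ge\Delta^{1+\delta}\max w$. Then $H$ has a matching $M$ with $w(M)=(1\pm\Delta^{-\eps})w(H)/\Delta$ for each of them.
\end{theorem}

\begin{lemma}\label{lem:nibble}
There is a constant $\alpha>0$ such that the following holds. Let $p$ be admissible, let $W$ be sparse, let $U\subseteq W$ be $O(p/L)$-bounded and let $G=\hjnp\setminus W$. Then wvhp $G\cup U$ has a packing whose leave is $pD^{-\alpha}$-bounded.
\end{lemma}

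\begin{proof}
Let $Z$ be the complement of $W$. A block has \emph{type $0$} if all its $j$-sets lie in $Z$, and \emph{type $1$} if one lies in $U$ and the others in $Z$. We first find weights $0\le c(K)=O(1)$ on these blocks such that for every $f\in Z\cup U$ the sum
\[
Y_f=\sum_{K\supseteq f}c(K)\Ind{\partial K\setminus\{f\}\subseteq G\cup U}
\]
has expectation exactly $D$.

For $f\in U$, share weight $n^{k-j}$ equally among the $\Theta(n^{k-j})$ type $1$ blocks on $f$. By~\eqref{eq:bounded}, type $1$ blocks contribute $O(D/L)$ to $\EE Y_g$ for $g\in Z$. So the type $0$ blocks on each $g\in Z$ must receive a prescribed total weight $(1-o(1))n^{k-j}$. We achieve this by the boosting method of~\cite{GKLO}. Give each of them weight $(k-j)!$, which leaves an error $o(n^{k-j})$ at each $g$. For every $(k+j)$-set $J\supseteq g$, the indicator of $g$ is a linear combination, with bounded coefficients, of the cliques inside $J$ (see~\cite[Section~4]{K24}). Correct the error at $g$ by averaging these combinations over the $\Theta(n^k)$ sets $J$ all of whose $j$-sets lie in $Z$. A block lies in $O(n^j)$ sets $J$, so its weight changes by $o(1)$ in total, as required.

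Let $c=O(1)$ bound all the weights. Form an $r$-uniform hypergraph $H$ with vertex set $G\cup U$ by keeping each weighted clique of $G\cup U$ independently with probability $c(K)/c$. By Lemma~\ref{lem:count} and a Chernoff bound, wvhp its degrees are $(1+O(D^{-\beta}))D/c$ and its codegrees are at most $D^{1-\beta}$. Apply Theorem~\ref{thm:EGJ} with $\delta=1/(4k)$ and $\Delta=(1+D^{-\delta})D/c$. For each $(j-1)$-set $g$, use the weight function counting the $j$-sets of a clique which contain $g$. Its total is $(1-O(D^{-\delta}))\Delta$ times the degree of $g$ in $G\cup U$. Wvhp this degree is $\Theta(pn)=\Omega(D^{1/k})$, so the theorem applies. The resulting packing leaves $O(D^{-\eps}pn)$ edges at each $g$, and we take $\alpha=\eps/2$.
\end{proof}

Finally, we need to find a well-spread family of blocks among the cliques of $\hjnp$. Given $U\subseteq W$, call a block \emph{free} if it has no $j$-set in $W$. Call it \emph{anchored} if it has exactly one, and that one lies in $U$.

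\begin{theorem}[Frankston, Kahn, Narayanan and Park~\cite{FKNP}]\label{thm:FKNP}
There is an absolute constant $C_0$ such that the following holds. Let $\cD$ be a random subset of a finite set with $|\cD|\le m$ and $\Pr(\cY\subseteq\cD)\le\sigma^{|\cY|}$ for all $\cY$. Then a binomial random subset of density at least $C_0\sigma\log m$ contains a possible value of $\cD$ with probability tending to $1$ as $m\to\infty$.
\end{theorem}

\begin{lemma}\label{lem:plant}
Let $p\le1/2$ be admissible and let $U\subseteq W$ be $pL^{-5}$-bounded. Put $\sigma(K)=pL^{-4}n^{j-k}$ for free blocks and $\sigma(K)=Ln^{j-k}$ for anchored blocks. Let $\cD$ be a random family of such blocks with $\Pr(\cY\subseteq\cD)\le\prod_{K\in\cY}\sigma(K)$ for all $\cY$. Then whp $\hjnp$ contains $\bigcup_{K\in\cD}\partial K\setminus W$ for some possible value of $\cD$.
\end{lemma}

\begin{proof}
Let $\cK$ contain each free or anchored block independently with probability $\pi(K)=L^2\sigma(K)$. Then whp $\cK$ contains a possible value of $\cD$. To see this, replace each $K$ by $\lceil\sigma(K)/\min\sigma\rceil$ copies, choose a random copy of each member of $\cD$, and apply Theorem~\ref{thm:FKNP}.

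Write $E(K)=\partial K\setminus W$, let $\xi=\cH^j(n,p/2)\setminus W$ be independent of $\cK$, and let $\Gamma=\xi\cup\bigcup_{K\in\cK}E(K)$. It suffices to couple so that whp $\Gamma\subseteq\hjnp$. (Riordan~\cite{Riordan} constructed a coupling of this kind at lower densities.) For $f\notin W$ and a $j$-graph $Y$, let
\[
N_Y(f)=\sum_{K:\,f\in E(K)\subseteq Y\cup\{f\}}\pi(K)p^{-|E(K)|}.
\]
Call $Y$ \emph{good} if $N_Y(f)\le1/L$ for all $f$, and \emph{very good} if $Y\cup E(K')$ is good for every free or anchored $K'$. Both properties are decreasing.

Wvhp $Y=\hjnp\setminus W$ is very good. Indeed, $L^2DN_Y(f)$ has the form in Lemma~\ref{lem:count}, with $T=f$ and $w=L^5\mathbf 1_U$, so $N_Y(f)=O(L^{-2})$. A block $K$ which starts to contribute when $E(K')$ is added has $|T|>j$ for $T=f\cup(K\cap K')$. By the same lemma, such blocks add only $O(L^{-2}D^{-\beta})$.

We claim that if $Y$ is good and $f\notin Y\cup W$, then
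\begin{equation}\label{eq:ratio}
\Pr(\Gamma=Y\cup\{f\})\le p\,\Pr(\Gamma=Y).
\end{equation}
Given $(\xi,\cK)$ with $\Gamma=Y\cup\{f\}$, delete from $\cK$ the blocks containing $f$, add their other $j$-sets outside $W$ to $\xi$, and delete $f$ from $\xi$ if it is there. The result has $\Gamma=Y$. To reverse this we choose the deleted blocks, which of their other $j$-sets were absent from $\xi$, and whether $f$ was in $\xi$. Summing the probability ratios over these choices, with $\rho=p/(2-p)\le2p/3$, gives at most
\[
(1+\rho)\prod_{K}\Big(1+2\pi(K)(2/p)^{|E(K)|-1}\Big)-1\le(1+\rho)\exp\big(2^rpN_Y(f)\big)-1\le p.
\]
Here the product is over the blocks counted in $N_Y(f)$. This proves~\eqref{eq:ratio}.

Thus, conditioned on being good, $\Gamma$ contains each $j$-set with probability at most $p$ whatever the status of the others. It is therefore stochastically dominated by $\hjnp\setminus W$. The same holds for the $j$-graph $\Gamma_i$ in which only the first $i$ blocks, in some fixed order, are sampled. Hence
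\[
\Pr(\Gamma_{i+1}\text{ good})\ge\Pr(\Gamma_i\text{ very good})\ge(1-n^{-\omega(1)})\Pr(\Gamma_i\text{ good}).
\]
Since $\Gamma_0=\xi$ is good wvhp, so is $\Gamma$, and the coupling exists.
\end{proof}

\section{Proof of Theorem~\ref{thm:most}}\label{sec:most}

We first describe a gadget which trades one crown for boundedly many crowns in random positions. As a model, take a block $Q$, a crown $F$ on $Q$, and a cap on each $j$-set of $F$, where every cap uses its own $k-j$ new vertices. Let $V_0$ be the resulting vertex set and let $F'$ be the sum of the caps on the $j$-sets of $F$.

\begin{lemma}\label{lem:model}
There are blocks $K_1,\dots,K_\ell$, using $V_0$ and some new vertices, and a partition $[\ell]=I^+\cup I^-$ such that
\begin{equation}\label{eq:model}
\sum_{i\in I^+}\partial K_i=F'+\sum_{i\in I^-}\partial K_i
\end{equation}
and each $K_i\cap V_0$ is contained in a $j$-set of $F'$.
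\end{lemma}

\begin{proof}
By~\cite[Lemma~3.1]{K24}, there is a $j$-graph $\Omega$ with two decompositions $\Upsilon^\pm$ and a block $P\in\Upsilon^+$ such that, for each $e\in\partial P$, the block $P_e\in\Upsilon^-$ containing $e$ meets $P$ exactly in $e$. All other blocks then meet $P$ in fewer than $j$ vertices.

Write $B_f$ for the block of the cap on $f$. Then
\[
F'=\partial Q-\sum_{f\in\partial Q}\partial B_f+\sum_{e\in F}\partial B_e.
\]
Each $j$-set of these blocks either belongs to $F'$, or lies in exactly two of them with opposite signs. Identify each block in turn with $P$ in a new copy of $\Omega$, and replace it by $\Upsilon^--(\Upsilon^+\setminus\{P\})$. Each $j$-set $e$ of the second kind now lies in two blocks of opposite sign, which meet each other and $V_0$ exactly in $e$. Identify the positive one with $P$ and the negative one with $P_e$ in another new copy of $\Omega$. Replace the pair by $(\Upsilon^-\setminus\{P_e\})-(\Upsilon^+\setminus\{P\})$, in which no block contains $e$.

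These operations preserve the sum of the cliques. Every resulting block meets $V_0$ in a $j$-set of $F'$, or in fewer than $j$ vertices of one of the original blocks. A set of the latter kind is contained in a $j$-set of $F'$.
\end{proof}

A \emph{switch} for an arbitrary crown $F$ on $[n]$ is built by three choices.
\begin{itemize}
\item Choose an \emph{outer cap} on each $j$-set of $F$, counted with multiplicity, and let $F'$ be their sum. This gives a map $V_0\to[n]$ which is injective on each $j$-set of the model's $F'$.
\item Choose a \emph{placement}, i.e.\ an injection of the new vertices of Lemma~\ref{lem:model} into the unused vertices of $[n]$. This gives \emph{inner blocks} $K_1,\dots,K_\ell$ satisfying~\eqref{eq:model}.
\item Choose an \emph{inner cap} for each occurrence of a $j$-set on the left of~\eqref{eq:model}. These form \emph{inner crowns} $F_i$ on $K_i$ for $i\in I^+$. By~\eqref{eq:model}, the same caps can be regrouped, in a way fixed in the model, into inner crowns $F_i$ on $K_i$ for $i\in I^-$ and one cap on each $j$-set of $F'$.
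\end{itemize}
The \emph{body} $E$ of the switch is the sum of its outer and inner caps. A $j$-set and a cap on it form a clique, so
\begin{equation}\label{eq:switch}
E+F-\sum_{i\in I^+}F_i\qquad\text{and}\qquad E-\sum_{i\in I^-}F_i\qquad\text{are both decomposable.}
\end{equation}
Thus absorbing the inner crowns is enough to absorb $F$.

We now prove Theorem~\ref{thm:most}. Let $q=pL^{-15}$. We may assume that $\hjnp$ contains independent binomial random $j$-graphs $\Gout$ of density $q$, $\Gin$ of density $pL^{-4}$, and $G^1,\dots,G^\ell,G^*$ of density $p^*=pL^{-2}$. Wvhp each is bounded by twice its density. All choices not described as random are made by a fixed rule.

\smallskip
\noindent\textbf{Step 1: Outer caps and placements.}
We build $L^3$ switches for each crown of $\cT$. By Lemma~\ref{lem:caps} we may choose all their outer caps disjointly in $\Gout\setminus W$. Let $U$ be the union of these caps, which is $2q$-bounded.

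Call a $j$-set of an inner block \emph{virtual} if it contains a new vertex. Virtual $j$-sets need not be edges of any of our random $j$-graphs. Choose the placements one at a time, each uniformly among those whose virtual $j$-sets avoid $W\cup\Gout$ and the virtual $j$-sets of earlier switches. Abort if the set $V$ of all virtual $j$-sets ceases to be $(qL/2)$-bounded. Until then, almost all placements are allowed at each step.

Let $S$ be a subset of an inner block of the model and let $I=S\cap V_0$. Given the past, a switch maps $S$ to a prescribed set with probability $O(n^{|I|-|S|})$, and only if the image of $I$ lies in that set. The image of $I$ is contained in a $j$-set of $U$ belonging to this switch alone. So the sum of these probability bounds over all switches is
\begin{equation}\label{eq:place}
O\big(qn^{j-|S|}\big)\ \text{ if }|I|<j,\qquad\quad O\big(n^{j-|S|}\big)\ \text{ if }|I|=j.
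\end{equation}
Taking $|S|=j-1$, a Chernoff bound shows that wvhp we do not abort.

\smallskip
\noindent\textbf{Step 2: Inner caps.}
The $j$-graph $U\cup V$ is $qL$-bounded, and each of its $j$-sets needs $O(1)$ inner caps. By Lemma~\ref{lem:caps} we may choose them all disjointly in $\Gin\setminus(W\cup\Gout\cup V)$.

\smallskip
\noindent\textbf{Step 3: Shattering.}
We define sets of switches $\cA_1\supseteq\dots\supseteq\cA_{\ell+1}$, where $\cA_1$ contains all switches. Call a crown of $\cT$ \emph{$i$-healthy} if at least $3^{1-i}L^3$ of its switches lie in $\cA_i$. Let $N=\lceil p^*n^jD(p^*)^{-\alpha}\rceil$.

Suppose that $\cA_i$ is defined. Let $H_i$ be obtained from $G^i$ by deleting $W$, $V$, $\Gout$, $\Gin$ and $G^1,\dots,G^{i-1}$. For $\cB\subseteq\cA_i$ write $F_i(\cB)$ for the sum of the $i$-th inner crowns of the switches in $\cB$. This is a subgraph of $\Gin$. By Lemma~\ref{lem:nibble} and Markov's inequality, wvhp at least half of all $\cB$ are such that $H_i+F_i(\cB)$ has a packing whose leave has at most $N$ edges. There are at most $e^{2jLN}$ such leaves. Hence there are a $j$-graph $\Lambda$ and a family $\cP$ of subsets of $\cA_i$ such that
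\[
|\cP|\ge2^{|\cA_i|}e^{-3jLN}\qquad\text{and}\qquad H_i+F_i(\cB)-\Lambda\text{ is decomposable for all }\cB\in\cP.
\]

Recall that $\cP$ \emph{shatters} a set $\cA$ if every subset of $\cA$ equals $\cB\cap\cA$ for some $\cB\in\cP$. Pajor's form of the Sauer--Shelah lemma~\cite{Pajor} states that $\cP$ shatters at least $|\cP|$ sets. A uniformly random subset of $\cA_i$ keeps less than a third of the switches of a given $i$-healthy crown with probability $e^{-\Omega(L^3)}$, independently for different crowns. Since $|\cT|\le n^j$, the probability that this happens for at least $N$ crowns is less than $e^{-3jLN}$. So we may choose a shattered set $\cA_{i+1}$ such that all but at most $N$ of the $i$-healthy crowns are $(i+1)$-healthy.

We say that the switches of $\cA_i\setminus\cA_{i+1}$ are \emph{dropped}, and we put their $i$-th inner blocks into a family $\cD$. Let
\[
R_i=H_i-\Lambda+\sum_{\gamma\in\cA_i\setminus\cA_{i+1}}\big(F_i(\gamma)+\partial K_i(\gamma)\big).
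\]
We claim that $R_i$ absorbs the $i$-th inner crowns of $\cA_{i+1}$. Given $\cB'\subseteq\cA_{i+1}$, choose $\cB\in\cP$ with $\cB\cap\cA_{i+1}=\cB'$. Then
\begin{multline*}
R_i+F_i(\cB')=\big(H_i+F_i(\cB)-\Lambda\big)+\sum_{\gamma\in\cB\setminus\cA_{i+1}}\partial K_i(\gamma)\\
+\sum_{\gamma\in\cA_i\setminus(\cB\cup\cA_{i+1})}\big(F_i(\gamma)+\partial K_i(\gamma)\big),
\end{multline*}
and every term on the right is decomposable. In particular $R_i$ is non-negative.

Let $\cT'$ consist of the $(\ell+1)$-healthy crowns. It omits at most $\ell N\le pn^jL^{-100}$ crowns. For each member of $\cT'$ choose one of its switches in $\cA_{\ell+1}$, and let $R$ be the sum of their bodies and $R_1,\dots,R_\ell$. By~\eqref{eq:switch}, $R$ absorbs $\cT'$.

A dropped switch contributes to $R$ only one inner crown and the clique of its block. This clique consists of virtual $j$-sets of the switch and at most one $j$-set of its outer caps. Therefore $R$ has no repeated $j$-sets, it avoids $W$, and apart from the virtual $j$-sets of the blocks in $\cD$ it lies in $\Gout\cup\Gin\cup G^1\cup\dots\cup G^\ell$.

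\smallskip
\noindent\textbf{Step 4: Making the dropped blocks real.}
Whp the $j$-graphs $\Gout,\Gin,G^1,\dots,G^\ell$ are such that, given them, Steps 1--3 succeed with probability at least $1/2$ over the placements. Fix such $j$-graphs. The distribution of the placements depends only on $\Gout$, so~\eqref{eq:place} still applies.

With respect to $U\subseteq W\cup\Gout$, an inner block is free if it has fewer than $j$ vertices from $V_0$, and anchored otherwise. Crucially, $\cD$ contains at most one block from each switch. To bound $\Pr(\cY\subseteq\cD)$ we may therefore sum over all assignments of the blocks of $\cY$ to distinct switches. By~\eqref{eq:place} with $|S|=k$, the result is at most a product with a factor $O(qn^{j-k})$ for each free block and $O(n^{j-k})$ for each anchored block. Conditioning on success at most doubles these factors.

So Lemma~\ref{lem:plant} applies with density $p^*$. Whp there is a successful outcome in which all virtual $j$-sets of the blocks in $\cD$ lie in $G^*$. For this outcome $R\subseteq\hjnp\setminus W$, as required.\qed

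\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Besides Theorem~\ref{thm:most}, we use the following result, which involves no randomness.

\begin{theorem}[Delcourt and Postle~\cite{DP}]\label{thm:DP}
There is a constant $C_1$ such that the following holds. Let $X_1$ be a $\theta$-bounded $j$-graph with $n^{-1/j}L\le\theta\le1/C_1$. Then there are a $C_1\theta$-bounded $j$-graph $A_0$ disjoint from $X_1$ and a family $\cQ$ of blocks, with every $j$-set in at most $C_1$ of them, such that $\partial Q\subseteq X_1\cup A_0$ for all $Q\in\cQ$, and for every divisible $\Lambda\subseteq X_1$ some subfamily of $\cQ$ decomposes $\Lambda\cup A_0$.
\end{theorem}

We will apply Theorem~\ref{thm:most} in many disjoint random $j$-graphs, which are not quite independent. The next lemma compensates for this. It is an inequality of Brascamp--Lieb type, compare~\cite{CLL}.

\begin{lemma}\label{lem:BL}
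Colour the $j$-sets independently. Consider disjoint sets of colours, indexed by $t$, each of total probability at most $1/2$. Suppose that the event $\mathcal E_t$ is determined by the colour classes in the $t$-th set. Then $\Pr(\bigcap_t\mathcal E_t)\le\prod_t\Pr(\mathcal E_t)^{1/5}$.
\end{lemma}

\begin{proof}
Let $\mu$ be the law of the colouring and let $\nu$ be $\mu$ conditioned on $\bigcap_t\mathcal E_t$. A subscript $t$ indicates that all colours outside the $t$-th set are merged into one. The relative entropies satisfy $\KL(\nu\|\mu)=-\log\Pr(\bigcap_t\mathcal E_t)$ and $\KL(\nu_t\|\mu_t)\ge-\log\Pr(\mathcal E_t)$. So it suffices to show $\sum_t\KL(\nu_t\|\mu_t)\le5\,\KL(\nu\|\mu)$. By the chain rule and convexity, we need only prove this for a single $j$-set and arbitrary $\nu$.

Let $h(a,b)=a\log(a/b)-a+b\ge0$, so that $\KL(\nu\|\mu)=\sum_ch(\nu(c),\mu(c))$. Let $s_t$ be the part of this sum over the $t$-th set of colours, and let $a$ and $b$ be the masses of that set under $\nu$ and $\mu$. Then $\KL(\nu_t\|\mu_t)=s_t+h(1-a,1-b)$, and
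\[
h(1-a,1-b)\le\frac{(a-b)^2}{1-b}\le2(a-b)^2\le4h(a,b)\le4s_t
\]
by the log-sum inequality. Summing over $t$ proves the lemma.
\end{proof}

We generate $G=\hjnp$ as follows. Each $j$-set independently receives at most one colour. There are three colour classes $X,X',X''$ of densities $pL^{-57}$, $pL^{-46}$ and $pL^{-35}$. There are also $L^2$ \emph{rounds}. Each round has its own classes $\Gout$ of density $\pout=pL^{-34}$, $\Gin$ of density $pL^{-33}$, and $G^1,\dots,G^\ell$ of density $pL^{-5}$. All coloured $j$-sets are edges of $G$, and wvhp they form an $O(pL^{-3})$-bounded $j$-graph. Uncoloured $j$-sets are edges with the probability $p'\ge p/2$ which makes the overall density $p$.

Given some of the colour classes, any other class is a binomial random $j$-graph of at least its nominal density, and at most $1+o(1)$ times it, with the given classes deleted. So the results of Sections~\ref{sec:cliques} and~\ref{sec:most} apply to it.

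\smallskip
\noindent\textbf{Step 1: Reduction to crowns.}
By Lemma~\ref{lem:caps}, choose disjoint caps in $X'$, one on each $j$-set of $X$. Together with $X$ they form a divisible $j$-graph $X_1$. Apply Theorem~\ref{thm:DP} with $\theta=3pL^{-46}$, which is allowed because $p^jn\ge D^{1/k}$. By Lemma~\ref{lem:caps} again, choose disjoint caps in $X''$, one on each $j$-set of $X_1\cup A_0$, and let $A_1$ be their union. These caps define a crown on each $Q\in\cQ$. Let $\cF$ be the family of these crowns. Their sum is $O(\pout/L)$-bounded and has multiplicities $O(1)$.

Suppose that $R$ absorbs $\cF$ and that $\Lambda\subseteq X$ is divisible. The $j$-sets of $\Lambda$ form cliques with their caps. The rest of $A_1$ consists of the caps on $(X_1\setminus\Lambda)\cup A_0$. Since $X_1\setminus\Lambda$ is divisible, this is the sum of a subfamily of $\cF$. Hence
\begin{equation}\label{eq:absorber}
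A_1+R+\Lambda\text{ is decomposable for every divisible }\Lambda\subseteq X.
\end{equation}
In Steps 2 and 3 we find such an $R$ within the colour classes of the rounds.

\smallskip
\noindent\textbf{Step 2: A symmetric experiment.}
We first consider one round by itself, with no reference to $\cF$. For a block $K$ and a $j$-set $f$, let
\[
\lambda(K)=n^{j-k}\big(\pout+|\partial K\cap\Gout|\big),\qquad w(f)=\sum_{K\supseteq f}\lambda(K).
\]
If $\Gout$ is $2\pout$-bounded, then $w(f)=O(\pout+\Ind{f\in\Gout})$ by~\eqref{eq:bounded}. By Lemma~\ref{lem:load}, wvhp the round is \emph{regular}, meaning that the following hold with suitable constants.
\begin{itemize}
\item Each of $\Gout$ and $\Gin$ is bounded by twice its density. In each of them every $j$-set has a cap, and a random cap contains any given $j$-set with probability at most $1/L$.
\item The constant weight $\pout$ has loads $O(1)$ in $\Gout$, and $w$ has loads $O(1/L)$ in $\Gin$.
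\end{itemize}

In a regular round, for each $i\in[\ell]$ let $\cT_i$ be the following Poisson process of crowns. Each block $K$ appears $\Po(\lambda(K))$ times, and each appearance receives independent random caps from $\Gin$. Among all pairs $(R_i,\cT_i')$ in which $R_i\subseteq G^i$ absorbs $\cT'_i\subseteq\cT_i$, choose uniformly at random one with $|\cT_i'|$ maximal. We call the crowns of $\cT'_i$ \emph{served}. Let $\varphi_i(K)$ be the probability, given the colour classes of the round, that one extra crown on $K$, generated in the same way and added to $\cT_i$, is not served. By the Mecke formula~\cite[Theorem~4.1]{LP}, $\sum_K\lambda(K)\varphi_i(K)$ is the conditional expected number of unserved crowns.

The expected multiplicity of a $j$-set in the sum of $\cT_i$ is its $w$-load. So wvhp the multiplicities are at most $L^2$, and the sum is $2pL^{-31}$-bounded. Theorem~\ref{thm:most} therefore applies to $G^i$, with $W=\Gout\cup\Gin$. Since $|\cT_i|$ is Poisson with mean $O(\pout n^j)$, the event of probability $o(1)$ on which it fails contributes $o(\pout n^j)$. Thus
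\begin{equation}\label{eq:unserved}
\EE\Big(\Ind{\text{regular}}\sum_K\lambda(K)\varphi_i(K)\Big)=o(\pout n^j).
\end{equation}

For a $j$-set $e$ define
\begin{align*}
\nu_e(K)&=\sum_{g\in\Gout}\Pr\big(g\in\text{random cap on }e\text{ in }\Gout\big)\sum_{I\subseteq g\cap K}n^{|I|-k},\\
\psi(e)&=\sum_{i=1}^\ell\sum_K\nu_e(K)\varphi_i(K).
\end{align*}
Since $\Gout$ is $2\pout$-bounded, any weight function $u$ with loads at most $\theta$ in $\Gout$ satisfies
\begin{equation}\label{eq:dominate}
\sum_eu(e)\nu_e(K)=O\big(\theta\lambda(K)\big).
\end{equation}
Taking $u=\pout$ and using~\eqref{eq:unserved} gives $\sum_e\EE(\Ind{\text{regular}}\psi(e))=o(n^j)$. The experiment is invariant under permutations of the vertices, so all summands are equal, and each is $o(1)$.

Fix a small constant $\eps_0>0$. Call a round \emph{bad for $e$} if it is not regular or if $\psi(e)>\eps_0$. This event has probability $o(1)$ and is determined by the colour classes of the round. By Lemma~\ref{lem:BL}, the probability that at least $L^2/(2r^2)$ rounds are bad for $e$ is at most
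\[
2^{L^2}o(1)^{L^2/(10r^2)}=n^{-\omega(1)}.
\]
A crown has fewer than $r^2$ $j$-sets. So wvhp, for every crown $F$, at least half of the rounds are bad for no $j$-set of $F$.

\smallskip
\noindent\textbf{Step 3: Absorbing every crown.}
Condition on all colour classes. We may assume the conclusion of Step 2, and that all rounds are regular. By Lemma~\ref{lem:load}, applied given $X,X',X''$, we may also assume that $\sum_{F\in\cF}F$ has loads $O(1/L)$ in $\Gout$ in every round.

Independently in each round, give every $F\in\cF$ a $\Po(1)$ number of switches. Each has independent random outer caps from $\Gout$, a uniformly random placement, and independent random inner caps from $\Gin$. By Lemma~\ref{lem:model}, a switch for $F$ satisfies
\begin{equation}\label{eq:inner}
\Pr(K_i=K)=O\Big(\sum_{e\in F}\nu_e(K)\Big).
\end{equation}
By~\eqref{eq:dominate}, the sum of~\eqref{eq:inner} over $F\in\cF$ is $O(\lambda(K)/L)\le\lambda(K)$. So the $i$-th inner crowns of all switches in the round form a Poisson process, which we complete to a copy of $\cT_i$ by adding an independent Poisson process. We then choose $(R_i,\cT_i')$ as in Step 2, without regard to which crowns came from switches.

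Call a switch \emph{successful} if its body has no repeated $j$-set, its body meets no other body in the round, and $F_i\in\cT_i'$ for every $i$. Any given $j$-set lies in $O(1/L)$ bodies in expectation. For outer caps this is our assumption on loads, and for inner caps it follows from the bound on $w$-loads. Two caps of the same switch meet with probability $O(1/L)$. By the Mecke formula and~\eqref{eq:inner}, the expected number of unsuccessful switches for $F$ is therefore
\[
O(1/L)+O\Big(\sum_{e\in F}\psi(e)\Big).
\]
If the round is bad for no $j$-set of $F$ and $\eps_0$ is small enough, this is at most $1/10$. In that case $F$ has a successful switch in the round with probability at least $1-\exp(-1)-1/10>1/2$.

The rounds are independent given the colouring, so wvhp every $F\in\cF$ has a successful switch. Choose one for each $F$. Let $R$ be the sum of their bodies and of the $j$-graphs $R_i$ from all rounds. These parts are disjoint, and $R$ absorbs $\cF$ by~\eqref{eq:switch}.

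\smallskip
\noindent\textbf{Step 4: Completing the decomposition.}
Let $A=A_1\cup R$. It consists of coloured $j$-sets and is disjoint from $X$. Now expose the uncoloured edges. Apply Lemma~\ref{lem:nibble} with density $p'$, taking for $W$ the coloured $j$-sets and for its $U$ those outside $A\cup X$. We obtain a packing of $G\setminus(A\cup X)$ whose leave $\Lambda_0$ is $pL^{-70}$-bounded. We may also assume that $X$ satisfies the conclusion of Lemma~\ref{lem:caps}.

Let $U$ be as in Theorem~\ref{thm:main}, with $G\cup U$ divisible. Then $\Lambda_0\cup U$ is $pL^{-67}$-bounded and disjoint from $X$, so we can cover its $j$-sets using disjoint caps in $X$. What remains of $G\cup U$ is $A\cup\Lambda$ for some $\Lambda\subseteq X$. By~\eqref{eq:absorber} with the empty set, $A$ is divisible, and hence so is $\Lambda$. Thus $A\cup\Lambda$ is decomposable by~\eqref{eq:absorber}. This completes the proof.\qed

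\begin{proof}[Proof of Corollary~\ref{cor:packing}]
In (1), the expected number of cliques is $o(pn^j)$, and we apply Markov's inequality.

For (2), split $G=\hjnp$ at random into $G_2$ of density $pL^{-71}$ and the remainder $G_1$. By Theorem~\ref{thm:main} applied to $G_1$, whp $G\setminus Z$ is decomposable for every $Z\subseteq G_2$ which makes it divisible. So we only need a small such $Z$.

Let $M=\prod_{i<j}\binom{k-i}{j-i}$. By Lemma~\ref{lem:nibble}, $G$ has a packing with a $pL^{-81}$-bounded leave $\Lambda$. By Lemma~\ref{lem:caps}, there are disjoint caps in $G_2$ with $M-1$ on each $j$-set of $\Lambda$. If $Z$ is their union, then $G-Z$ differs from $M\Lambda$ by an integer combination of cliques, and so is divisible.

In a finite abelian group $\Gamma$ of exponent $M$, any sequence of at least $M(1+\log|\Gamma|)$ elements has a non-empty subsequence with sum zero~\cite[Theorem~1.1]{AGP}. Apply this to the degrees modulo $M$ of all sets of fewer than $j$ vertices, for which $\log|\Gamma|=O(n^{j-1})$. We can then delete divisible subgraphs from $Z$ until $|Z|=O(n^{j-1})$.

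For triangles, whp $G_2$ contains a spanning tree, a $4$-cycle and a $5$-cycle which are edge-disjoint. Deleting a suitable subgraph of the tree makes all degrees of $G$ even. Deleting at most one of the cycles then makes the number of edges a multiple of $3$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regular}]
Dudek, Frieze, Ruci\'nski and \v{S}ileikis~\cite{DFRS} proved that if $\gamma<1$ is at least a large constant times $(d/n+L/d)^{1/3}+1/n$, then the uniform random graph with $(1-\gamma)nd/2$ edges can be coupled to lie whp inside the random $d$-regular graph. Take $\gamma=(1+o(1))L^{-71}$ and $p=(1-2\gamma)d/n$. Then whp the random regular graph contains $\cH^2(n,p)$, whose degrees are at least $(1-3\gamma)d$. The remaining edges form a graph $U$ of maximum degree at most $3\gamma d\le pnL^{-70}$, and Theorem~\ref{thm:main} applies.
\end{proof}

\section{Concluding remark}
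The connectivity theorem of~\cite{CKK} is a hitting time result, and it is natural to ask for the same precision here. Does the random $j$-graph process have a packing with leave $O(n^{j-1})$ as soon as its isolated edges have all disappeared, which happens at $p$ of order $p_0(\log n)^{1/(r-1)}$? Our proof does not reach this far. It needs polylogarithmically many disjoint colour classes, each containing many cliques on every edge, whereas at that density a typical edge lies in only $O(\log n)$ cliques altogether. In particular, the sharp form of Yuster's conjecture is not settled here.

\end{document}
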